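\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage{titlesec}
\titleformat{\section}{\normalfont\Large\scshape\centering}{\thesection}{0.5em}{}
\titleformat{\subsection}{\normalfont\large\scshape\centering}{\thesubsection}{0.3em}{}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\norm}[1]{\lVert #1\rVert}

\theoremstyle{plain}
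\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Unitary characters of reductive $p$-adic groups are uniformly bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the character of an irreducible unitary representation of a reductive group over a finite extension of $\Q_p$ is bounded, at each regular semisimple element, independently of the representation. This settles the Kim--Shin--Templier conjecture on characters of square-integrable representations, for every group and every prime $p$. The proof starts from an Ol'shanskii factorization in the Bruhat--Tits building, from which we deduce that the formal degree of a square-integrable representation is comparable to the dimension of its smallest $K$-type.
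\end{abstract}

\section{Introduction}

Throughout this paper, $F$ is a non-Archimedean local field of residual characteristic $p$, $G$ is the group of $F$-points of a connected reductive $F$-group and $Z$ is the centre of $G$. Representations are smooth and complex, and they are called \textbf{unitary} when they carry an invariant inner product. An irreducible unitary representation $\pi$ is \textbf{square-integrable} if its matrix coefficients are square-integrable modulo $Z$. It then has a \textbf{formal degree} $\deg(\pi)$, which plays the role of its dimension. When $F$ has characteristic zero, Harish-Chandra showed that the trace of an irreducible representation $\pi$ is given by a function $\Theta_\pi$ which is locally constant on the set of regular semisimple elements \cite{HC99}. This function is the \textbf{character} of $\pi$.

For a compact connected Lie group, Weyl's formula bounds the value of an irreducible character at a given regular element, however large the dimension may be. No formula of this generality is available for $G$. In their work on families of automorphic representations, Kim, Shin and Templier predicted that the character is nevertheless negligible in comparison with the formal degree.

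\begin{conjecture*}[Kim--Shin--Templier \cite{KST16}, \cite{KST20}]
Suppose that $F$ has characteristic zero and let $\gamma\in G$ be regular semisimple. Then $\Theta_\pi(\gamma)/\deg(\pi)$ tends to $0$ when $\pi$ runs over the square-integrable representations of $G$ and $\deg(\pi)$ tends to infinity.
\end{conjecture*}

The existing evidence concerns supercuspidal representations and relies on their construction. Kim, Shin and Templier treated the representations built by Yu \cite{Yu01}, under restrictions on $p$. The closest result that we know of is due to Szumowicz \cite{Szu23}. For semisimple $G$, she proved that $\Theta_\pi(\gamma)$ remains bounded when $\pi$ runs over the irreducible supercuspidal representations, provided that all of them are compactly induced from open subgroups that are compact modulo $Z$. This proviso is a long-standing conjecture. It is known for instance for $\mathrm{GL}_n$ \cite{BK93}, for classical groups when $p\neq 2$ \cite{Ste08}, for tamely ramified groups when $p$ does not divide the order of the Weyl group \cite{Kim07}, \cite{Fin21}, and in relative rank one \cite{Wei19}. To our knowledge it is open in general.

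Our main result needs no such hypothesis and covers the whole unitary dual. For a regular semisimple $\gamma\in G$, let $\nu(\gamma)$ be the largest of the numbers
\[
1,\qquad |\alpha(\gamma)|,\qquad |1-\alpha(\gamma)|^{-1},
\]
where $\alpha$ runs over the absolute roots of the maximal torus containing $\gamma$.

\begin{theoremletter}\label{thmA}
Suppose that $F$ has characteristic zero. There exist constants $C,A>0$ depending only on $G$ such that
\[
|\Theta_\pi(\gamma)|\leq C\,\nu(\gamma)^A
\]
for every irreducible unitary representation $\pi$ of $G$ and every regular semisimple $\gamma\in G$.
\end{theoremletter}

On a compact subset of $G$, the function $\nu$ is at most a constant times $|D|^{-1}$, where $D(\gamma)=\prod_\alpha(1-\alpha(\gamma))$ is the Weyl discriminant. Dividing by the formal degree, we obtain the following.

\begin{theoremletter}\label{thmB}
The Kim--Shin--Templier conjecture holds for every connected reductive group over every finite extension of $\Q_p$. More precisely, for every compact subset $\omega\subseteq G$ there is a constant $C_\omega$ such that
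\[
\frac{|\Theta_\pi(\gamma)|}{\deg(\pi)}\leq \frac{C_\omega}{|D(\gamma)|^{A}\deg(\pi)}
\]
for all square-integrable $\pi$ and all regular semisimple $\gamma\in\omega$.
\end{theoremletter}

The exponent $A$ that we obtain is far from the exponent $1/2$ of Harish-Chandra's estimate for a single representation. We also do not treat the orbital integrals at singular elements which are studied in \cite{KST20}.

Our strategy comes from groups acting on trees. Building on Ol'shanskii's work \cite{Ols77} and on its axiomatization \cite{Sem21}, Semal proved in \cite{Sem22} that Radu groups are uniformly admissible. (Houdayer and Morando have since obtained this for all boundary-$2$-transitive groups \cite{HM26}.) Semal's argument has two steps. First, the fixators of balls satisfy an \textbf{Ol'shanskii factorization}
\begin{equation}\label{eq:ols}
U\subseteq W\subseteq VU,
\end{equation}
where $W$ is obtained from $U$ by one step in the direction of $V$. This forces the cuspidal representations to be induced from compact open subgroups. Second, square-integrability turns this information into a bound on multiplicities.

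We follow the same two steps, with a building in place of the tree. The factorization \eqref{eq:ols} holds for Moy--Prasad subgroups. It does not give compact induction, but it does express the formal degree as an alternating sum with finitely many terms, a formula due to Schneider and Stuhler \cite{SS97} and in full generality to Meyer \cite{Mey06}. Such a sum is of no direct use for a lower bound, because its terms can be much larger than its value. Our observation is that these terms are highly divisible by $p$, since the irreducible representations of a pro-$p$ group have $p$-power dimension. This yields the following substitute for compact induction, in every characteristic. We normalise the Haar measure $\mu$ of $G/Z$ so that one, and hence every, open pro-$p$ subgroup has measure in $p^{\Z}$.

\begin{theoremletter}\label{thmC}
There exists an integer $n_G\geq 1$, prime to $p$, with the following property. For every square-integrable representation $\pi$ of $G$ there are an open subgroup $J\supseteq Z$ with $J/Z$ pro-$p$, an irreducible constituent $\theta$ of $\pi|_J$ and an integer $k\in\{1,\dots,n_G\}$ such that
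\[
\deg(\pi)=\frac{k}{n_G}\cdot\frac{\dim\theta}{\mu(J/Z)}.
\]
Furthermore, $\pi$ is compactly induced from an open subgroup containing $Z$ and pro-$p$ modulo $Z$ if and only if $\deg(\pi)\in\Z[1/p]$.
\end{theoremletter}

It follows that, for a fixed compact open subgroup $K$, the smallest $K$-types of a square-integrable representation occur with bounded multiplicity. In characteristic zero, the orbit method attaches to each $K$-type a subset of the Lie algebra. We deduce from Theorem \ref{thmC} that, in any irreducible representation, the $K$-types lying near a given Cartan subalgebra have bounded total multiplicity (Theorem \ref{thm:adm}). Finally, we show that only these $K$-types contribute to $\Theta_\pi(\gamma)$, and that each occurrence contributes a bounded amount.

\subsection*{Structure of the paper}
Sections \ref{sec:square} and \ref{sec:orbit} collect classical material on square-integrable representations and on the orbit method. Section \ref{sec:degree} contains the factorization and the proof of Theorem \ref{thmC}. The bound on multiplicities is established in Section \ref{sec:adm} and is used in Section \ref{sec:char} to prove Theorem \ref{thmA}. Two elementary ultrametric estimates are postponed to Appendix \ref{app}.

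\section{Square-integrable representations}\label{sec:square}

In this section $F$ has arbitrary characteristic. Its content is classical, and we refer to \cite{HC70} and \cite{Ren10} for the background. Let $(\pi,\mathcal V)$ be a square-integrable representation of $G$. Like every irreducible representation, it is admissible. Its formal degree is defined by the orthogonality relations
\begin{equation}\label{eq:schur}
\int_{G/Z}\langle\pi(g)v,w\rangle\,\overline{\langle\pi(g)v',w'\rangle}\,\mathrm d\mu(g)=\frac{\langle v,v'\rangle\,\overline{\langle w,w'\rangle}}{\deg(\pi)}.
\end{equation}
Let $J\supseteq Z$ be an open subgroup such that $J/Z$ is compact, and write $\mu(J)$ for $\mu(J/Z)$. The restriction $\pi|_J$ is an orthogonal sum of finite dimensional irreducible representations. Here and below, $m(\theta,\pi)$ denotes the multiplicity of an irreducible representation $\theta$ of a subgroup in the restriction of $\pi$.

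\begin{lemma}\label{lem:frame}
Let $\mathcal W\subseteq\mathcal V$ be a finite dimensional $J$-invariant subspace, and let $\Pi_{g}$ be the orthogonal projection onto $\pi(g)\mathcal W$. For every unit vector $v\in\mathcal V$ we have
\[
\sum_{gJ\in G/J}\norm{\Pi_g v}^2=\frac{\dim\mathcal W}{\mu(J)\deg(\pi)}.
\]
\end{lemma}
\begin{proof}
If $(w_i)$ is an orthonormal basis of $\mathcal W$, then $\norm{\Pi_gv}^2=\sum_i|\langle\pi(g)w_i,v\rangle|^2$. Integrate this over $G/Z$ and apply \eqref{eq:schur}.
\end{proof}

\begin{lemma}\label{lem:mult}
For every irreducible constituent $\theta$ of $\pi|_J$ we have
\[
m(\theta,\pi)\deg(\pi)\leq\frac{\dim\theta}{\mu(J)}.
\]
Furthermore, $\deg(\pi)=\dim\theta/\mu(J)$ if and only if $\pi$ is isomorphic to the compactly induced representation $\ind_J^G\theta$.
\end{lemma}
\begin{proof}
Let $m=m(\theta,\pi)$. Choose $m$ isometric $J$-embeddings of $\theta$ in $\mathcal V$ with orthogonal images, and let $v_1,\dots,v_m$ be the images of a unit vector $v$. By \eqref{eq:schur}, the function $\varphi(g)=\sum_i\langle\pi(g)v_i,v_i\rangle$ has squared norm $m/\deg(\pi)$. On $J$ it equals $m\langle\theta(g)v,v\rangle$, whose squared norm is $m^2\mu(J)/\dim\theta$. This gives the inequality.

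If $\deg(\pi)=\dim\theta/\mu(J)$, then $m=1$ and $\varphi$ vanishes outside $J$ for every choice of $v$. By polarization, the translates of the space of $\theta$ by representatives of $G/J$ are pairwise orthogonal. They span $\mathcal V$, so that $\pi\cong\ind_J^G\theta$. Conversely, $\ind_J^G\theta$ has a matrix coefficient equal to $\langle\theta(g)v,v\rangle$ on $J$ and to zero elsewhere, and \eqref{eq:schur} gives the value of the formal degree.
\end{proof}

\section{The orbit method}\label{sec:orbit}

In this section, as well as in Sections \ref{sec:adm} and \ref{sec:char}, the field $F$ has characteristic zero. Restriction of scalars changes neither $G$ nor its set of regular semisimple elements, and it replaces $\nu$ by a fixed power of itself. We may therefore assume that $F=\Q_p$. We recall here Howe's description of the representations of small compact open subgroups.

Fix an algebraic embedding $G\subseteq\mathrm{GL}_N(\Q_p)$. Let $\g$ be the Lie algebra of $G$, let $d=\dim\g$, and write $gX$ for $\Ad(g)X$. For $j\geq 0$ we set
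\[
\kk=\g\cap p^2\mathrm M_N(\Z_p),\qquad K_j=G\cap\big(1+p^{j+2}\mathrm M_N(\Z_p)\big),\qquad K=K_0.
\]
Then $[\kk,\kk]\subseteq p^2\kk$, and the $K_j$ are uniform pro-$p$ groups which are normal in $K$. The exponential is a bijection $\kk\to K$ which sends the cosets of $p^j\kk$ to the cosets of $K_j$. In particular it identifies the Haar probability measures of $\kk$ and $K$, both of which we denote by $\vol$. In a basis of $\kk$, the group law is given by power series with coefficients in $\Z_p$. See \cite{DDMS99} for these facts.

We give $\g$ the norm with values in $p^\Z\cup\{0\}$ whose unit ball is $\kk$. The group $K$ acts by isometries. We also fix a non-degenerate invariant symmetric bilinear form $\beta$ on $\g$ and a character $\psi$ of $\Q_p$ with kernel $\Z_p$, and we let
\[
L=\{X\in\g\mid\beta(X,\kk)\subseteq\Z_p\}.
\]
The notation $a\ll b$ means that $a\leq Cb$ for a constant $C$ depending only on $G$ and on auxiliary data fixed once and for all. Such a constant never depends on a representation.

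For $Y\in\kk$ and $X\in\g$ we have
\begin{equation}\label{eq:exp}
e^YX-X=(1+\varepsilon_Y)[Y,X],\quad\text{where}\quad \varepsilon_Y=\sum_{i\geq1}\frac{(\ad Y)^i}{(i+1)!}\quad\text{and}\quad\norm{\varepsilon_Y}\leq\frac{\norm{Y}}{p}.
\end{equation}
Hence $\norm{e^YX-X}=\norm{[Y,X]}$. Since $[\kk,L]\subseteq p^2L$, the operator $1+\varepsilon_Y$ is also an automorphism of $L$.

\begin{theorem}[{\cite{How77}, \cite[Section 2]{Jai06}}]\label{thm:kirillov}
For every $j\geq0$ there is a bijection $\rho\mapsto\Omega_\rho$ from the set $\Irr(K_j)$ of classes of irreducible representations of $K_j$ onto the set of subsets of $\g$ of the form $K_jX+p^{-j}L$, with the following properties. The set $\Omega_\rho$ consists of $(\dim\rho)^2$ cosets of $p^{-j}L$, and for all $Y\in p^{j+1}\kk$ we have
\begin{equation}\label{eq:kirillov}
\tr\rho(e^Y)=\frac1{\dim\rho}\sum_{X\in\Omega_\rho/p^{-j}L}\psi(\beta(X,Y)).
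\end{equation}
\end{theorem}

For odd $p$ the formula holds on all of $p^j\kk$. The weaker form above has the advantage of including $p=2$. For $\rho\in\Irr(K_j)$, we put $\Omega_\rho^+=\Omega_\rho+p^{-j-1}L$, and we denote by $e_\rho$ the projection onto the $\rho$-isotypic component in any representation of $G$. The next lemma goes back to Howe and Harish-Chandra.

\begin{lemma}\label{lem:link}
Let $\pi$ be a representation of $G$.
\begin{enumerate}
\item If $\rho\in\Irr(K_i)$, $\rho'\in\Irr(K_j)$ and $g\in G$ satisfy $e_{\rho'}\pi(g)e_\rho\neq0$, then $g\Omega^+_\rho$ meets $\Omega^+_{\rho'}$.
\item Suppose that $\pi$ is irreducible and contains $\rho,\rho'\in\Irr(K)$. For all $X\in\Omega_\rho$ and $X'\in\Omega_{\rho'}$, some element of $X+p^{-1}L$ is $G$-conjugate to an element of $X'+p^{-1}L$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the conjugate of $\rho$ by $g$ and $\rho'$ have a common constituent on the group
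\[
gK_{i+1}g^{-1}\cap K_{j+1}=\exp(p^{i+1}g\kk\cap p^{j+1}\kk).
\]
Their characters are therefore not orthogonal on this group. By \eqref{eq:kirillov}, there are $X\in\Omega_\rho$ and $X'\in\Omega_{\rho'}$ such that $gX-X'$ lies in the dual of the lattice $p^{i+1}g\kk\cap p^{j+1}\kk$. This dual is $p^{-i-1}gL+p^{-j-1}L$, which proves (1). In (2), irreducibility provides a $g$ with $e_{\rho'}\pi(g)e_\rho\neq 0$. We conclude by (1), since $\Omega_\rho^+=K(X+p^{-1}L)$ and $\Omega_{\rho'}^+=K(X'+p^{-1}L)$.
\end{proof}

We use two measures of the size of an element $X\in\g$. By the elementary divisor theorem, there are bases $(b_i)$ and $(b_i')$ of $\kk$ and scalars $a_i\in\Q_p$ with $[b_i,X]=a_ib_i'$. We set
\[
S(X)=\prod_{i=1}^d\max(1,|a_i|)=\max_{0\leq i\leq d}\norm{\wedge^i\ad X}.
\]
This is also the index of $\{Y\in\kk\mid [Y,X]\in\kk\}$ in $\kk$. Next, if $\ad X$ acts on a subquotient $\mathfrak a$ of $\g$ with eigenvalues $\lambda_i\in\overline{\Q}_p$, counted with multiplicity, we set
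\[
\Delta_{\mathfrak a}(X)=\prod_i\max(1,|\lambda_i|).
\]
Unlike $S$, the function $\Delta_\g$ is invariant under $G$.

\begin{lemma}\label{lem:size}
The following hold.
\begin{enumerate}
\item If $\rho\in\Irr(K)$ and $X\in\Omega_\rho$, then $S(X)\ll(\dim\rho)^2\ll S(X)$.
\item If $\norm{X-X'}\leq r$ with $r\geq1$, then $S(X')\leq r^dS(X)$.
\item We have $\Delta_\g\leq S$ on $\g$, and $S\ll\Delta_\g$ on any fixed Cartan subalgebra.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:exp}, the stabilizer of $X+L$ in $K$ is the exponential of the lattice $\{Y\in\kk\mid[Y,X]\in L\}$. This lattice thus has index $(\dim\rho)^2$ in $\kk$, and (1) follows because $L$ and $\kk$ are commensurable. For (2), we may assume that $r$ is a power of $p$. If $Y\in\kk$ and $[Y,X]\in\kk$, then $[rY,X']\in\kk$, and we compare indices. Finally, $\Delta_\g(X)$ is the largest of the spectral radii of the operators $\wedge^i\ad X$. A spectral radius is at most the norm. The two are comparable for operators that are diagonal in a fixed basis over $\overline\Q_p$, which gives (3).
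\end{proof}

\section{Formal degrees of the square-integrable representations}\label{sec:degree}

We allow again $F$ to have arbitrary characteristic, and we prove Theorem \ref{thmC}. The results of Sections \ref{sec:filtration} and \ref{sec:facto} are known in substance from \cite{SS97}, \cite{Vig97} and \cite{Mey06}, and cancellations of the same kind appear in \cite{MS10}, \cite{BKV16} and \cite{BCM19}. We include a direct derivation from \eqref{eq:ols}, as it is short. The new argument is in Section \ref{sec:description}.

\subsection{The filtration}\label{sec:filtration}

Let $\mathcal B$ be the reduced Bruhat--Tits building of $G$. Its chambers are products of Euclidean simplices. The group $G$ has finitely many orbits of facets, and we fix a set $\mathcal R$ of representatives. The stabilizer $G_f$ of a facet $f$ is open, contains $Z$ and is compact modulo $Z$. By the Bruhat--Tits fixed point theorem, every subgroup that is compact modulo $Z$ is conjugate to a subgroup of $G_f$ for some $f\in\mathcal R$.

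Let $\ell\geq0$ be an integer and, for $x\in\mathcal B$, let $U_x=G_{x,\ell+}$ be the Moy--Prasad subgroup, the valuation of $F$ having image $\Z$. We use the following standard properties, see \cite{MP96}, \cite{Vig97} and \cite{KP23}.
\begin{itemize}
\item The group $U_x$ is an open pro-$p$ subgroup of $G$ and $gU_xg^{-1}=U_{gx}$. As $\ell$ varies, these groups form a basis of neighbourhoods of the identity.
\item The group $U_x$ only depends on the facet $f$ containing $x$, and we denote it by $U_f$. If $f$ is a face of $f'$, then $U_f\subseteq U_{f'}$.
\item If $z$ lies on the geodesic $[x,y]$, then $U_z\subseteq U_xU_y$.
\end{itemize}
Let us recall why the last property holds. Choose an apartment containing $x$ and $y$, and a system of positive roots that are non-negative on $x-y$. The corresponding Iwahori decomposition writes $U_z$ as the product of a positive part, a Levi part and a negative part. The first two lie in $U_x$ and the third lies in $U_y$.

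\subsection{Factorization}\label{sec:facto}

Fix a chamber $c_0$ and an interior point $o$ of $c_0$. Let $f$ be a facet and let $y\in f$. Since $o$ lies on no wall, the points of $[o,y]$ which are close to $y$ and distinct from it lie in a chamber $c(f)$ having $f$ as a face (we put $c(c_0)=c_0$). In an apartment containing $f$ and $c_0$, this is the chamber adjacent to $f$ that lies on the same side as $o$ of every wall through $f$. In particular it does not depend on $y$.

\begin{proposition}\label{prop:facto}
For every facet $f$ we have
\[
U_f\subseteq U_{c(f)}\subseteq U_{c_0}U_f.
\]
Consequently, if $e_f$ denotes the averaging operator over $U_f$ in a representation of $G$, then $e_fv=e_{c(f)}v$ for every $U_{c_0}$-invariant vector $v$.
\end{proposition}
\begin{proof}
The facet $f$ is a face of $c(f)$, and $c(f)$ meets $[o,y]$. This gives the two inclusions. Taking inverses, we deduce that $U_{c(f)}=U_f\,(U_{c(f)}\cap U_{c_0})$. Averaging over $U_{c(f)}$ thus amounts to averaging first over $U_{c(f)}\cap U_{c_0}$, which does not change $v$, and then over $U_f$.
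\end{proof}

\begin{lemma}\label{lem:euler}
For every chamber $c$, the sum of $(-1)^{\dim f}$ over the facets $f$ with $c(f)=c$ equals $1$ if $c=c_0$, and $0$ otherwise.
\end{lemma}
\begin{proof}
We work in an apartment containing $c$ and $c_0$. Write $c$ as a product of simplices with vertex sets $I_1,\dots,I_t$, and let $\lambda_s$, for $s\in I_i$, be the barycentric coordinates. Let $I_i^-=\{s\in I_i\mid\lambda_s(o)<0\}$. This is a proper subset of $I_i$, because barycentric coordinates add up to $1$. All the $I_i^-$ are empty if and only if $c=c_0$.

A face $f$ of $c$ is given by non-empty subsets $I_i'\subseteq I_i$, namely the sets of coordinates that do not vanish on $f$. We have $c(f)=c$ if and only if each coordinate vanishing on $f$ is positive at $o$, that is, if and only if $I_i^-\subseteq I_i'$ for all $i$. The sum is therefore
\[
\prod_{i=1}^t\ \sum_{\substack{I_i^-\subseteq I'\subseteq I_i\\ I'\neq\varnothing}}(-1)^{|I'|-1}.
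\]
The $i$-th factor equals $1$ if $I_i^-$ is empty, and $0$ otherwise.
\end{proof}

\begin{theorem}[\cite{SS97}, \cite{Mey06}]\label{thm:EP}
Let $(\pi,\mathcal V)$ be a square-integrable representation, and let $\ell$ be so large that $\mathcal V^{U_{c_0}}\neq0$. Then
\[
\deg(\pi)=\sum_{f\in\mathcal R}(-1)^{\dim f}\,\frac{\dim\mathcal V^{U_f}}{\mu(G_f)}.
\]
\end{theorem}
\begin{proof}
Let $v\in\mathcal V^{U_{c_0}}$ be a unit vector. Consider the series $\sum_f(-1)^{\dim f}\norm{e_fv}^2$, taken over all the facets of $\mathcal B$. Apply Lemma \ref{lem:frame} to $J=G_f$ and $\mathcal W=\mathcal V^{U_f}$ for each $f\in\mathcal R$. It shows that the series converges absolutely, and that its sum is the right hand side of the statement divided by $\deg(\pi)$. We may also group the terms according to $c(f)$. By Proposition \ref{prop:facto} and Lemma \ref{lem:euler}, the sum is then $\norm{e_{c_0}v}^2=1$.
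\end{proof}

\subsection{Description of the formal degrees}\label{sec:description}

\begin{definition}
A \textbf{$p$-type} of a square-integrable representation $\pi$ is a pair $(J,\theta)$, where $J\supseteq Z$ is an open subgroup with $J/Z$ pro-$p$ and $\theta$ is an irreducible constituent of $\pi|_J$. Its \textbf{weight} is $\dim\theta/\mu(J)$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $(J,\theta)$ be a $p$-type of $\pi$. The kernel of $\theta$ is open and $Z$ acts by scalars, so $\theta$ is an irreducible projective representation of a finite $p$-group. Its dimension divides the order of that group. Hence every weight belongs to $p^\Z$. By Lemma \ref{lem:mult}, every weight is at least $\deg(\pi)>0$. There is therefore a smallest weight $h$, and \emph{every weight is an integer multiple of $h$}.

For $f\in\mathcal R$, let $J_f/Z$ be a Sylow pro-$p$ subgroup of $G_f/Z$. It is open, since it contains the normal pro-$p$ subgroup $U_fZ/Z$. Its index $n_f$ is prime to $p$ and does not depend on $\ell$ or on $\pi$. Let $n_G$ be the least common multiple of the $n_f$. Decomposing $\mathcal V^{U_f}$ under $J_f$, we see that $\dim\mathcal V^{U_f}/\mu(J_f)$ is a sum of weights. Thus
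\[
\frac{\dim\mathcal V^{U_f}}{\mu(G_f)}\in\frac{h}{n_f}\Z\subseteq\frac h{n_G}\Z.
\]
By Theorem \ref{thm:EP}, we have $\deg(\pi)=kh/n_G$ for some integer $k$. Since $0<\deg(\pi)\leq h$, we get $1\leq k\leq n_G$. This is the first assertion.

If $\deg(\pi)\in\Z[1/p]$, then $k/n_G\in\Z[1/p]$. As $n_G$ is prime to $p$, this forces $k=n_G$. By Lemma \ref{lem:mult}, $\pi$ is then compactly induced from any $p$-type of weight $h$. Conversely, if $\pi=\ind_J^G\theta$ with $J/Z$ open and pro-$p$, the same lemma shows that $\deg(\pi)$ is a weight, and hence a power of $p$.
\end{proof}

For a compact open subgroup $K\leq G$, let $\delta_K(\pi)$ be the smallest dimension of an irreducible constituent of $\pi|_K$. The following consequence of Theorem \ref{thmC} is the one that we shall use.

\begin{corollary}\label{cor:degree}
For every compact open subgroup $K\leq G$ there is a constant $C_K$ such that, for every square-integrable representation $\pi$ and every $\rho\in\Irr(K)$,
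\[
C_K^{-1}\delta_K(\pi)\leq\deg(\pi)\leq C_K\delta_K(\pi)\qquad\text{and}\qquad m(\rho,\pi)\leq C_K\frac{\dim\rho}{\delta_K(\pi)}.
\]
\end{corollary}
\begin{proof}
Lemma \ref{lem:mult}, applied to $KZ$, gives $m(\rho,\pi)\deg(\pi)\leq\dim\rho/\mu(KZ)$. It only remains to bound $\deg(\pi)$ from below. Let $(J,\theta)$ be as in Theorem \ref{thmC}. After conjugation, $J\subseteq G_f$ for some $f\in\mathcal R$. The $K$-translates of the space of $\theta$ span a space of dimension at most $[K:K\cap J]\dim\theta$, and
\[
[K:K\cap J]=\frac{\mu(KZ)}{\mu(J)}\,[J:KZ\cap J]\leq\frac{\mu(KZ)}{\mu(J)}\,[G_f:KZ\cap G_f].
\]
Hence $\delta_K(\pi)\leq\mu(KZ)\,[G_f:KZ\cap G_f]\,n_G\deg(\pi)$.
\end{proof}

\section{Uniform admissibility along a Cartan subalgebra}\label{sec:adm}

We return to the notation of Section \ref{sec:orbit}, and we fix a maximal torus $T$ of $G$ with Lie algebra $\ft$. For $r\geq1$, we say that $\rho\in\Irr(K)$ is \textbf{$r$-close to $\ft$} if there exist $X\in\Omega_\rho$ and $H\in\ft$ with $\norm{X-H}\leq r$. Bernstein's uniform admissibility theorem \cite{Ber74} bounds the total multiplicity of the $K$-types whose orbit lies near the origin. In this section we replace the origin by the whole of $\ft$.

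\begin{theorem}\label{thm:adm}
For every irreducible representation $\pi$ of $G$ and every $r\geq1$ we have
\[
\sum_{\rho\ r\text{-close to }\ft}m(\rho,\pi)\ll r^{3d}.
\]
\end{theorem}

The theorem is the conjunction of Lemma \ref{lem:count}, which bounds the number of non-zero terms, and of Proposition \ref{prop:mult}, which bounds each of them.

\begin{lemma}\label{lem:count}
The number of $\rho\in\Irr(K)$ that are $r$-close to $\ft$ and occur in a given irreducible representation of $G$ is $\ll r^d$.
\end{lemma}
\begin{proof}
Let $\chi_1,\dots,\chi_N$ be the weights of $\ft$ on $\overline\Q_p^{\,N}$. The function $\max_i|\chi_i|$ is a norm on $\ft$. Let $\rho$ and $\rho'$ be as in the statement, with corresponding elements $X,H$ and $X',H'$. By Lemma \ref{lem:link}(2), an element at distance $\ll r$ from $H$ is conjugate to an element at distance $\ll r$ from $H'$. These two matrices have the same eigenvalues. Applying Lemma \ref{lem:eigen} twice, in a fixed basis diagonalizing $\ft$, we find a permutation $s$ of $\{1,\dots,N\}$ such that
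\[
|\chi_i(H')-\chi_{s(i)}(H)|\ll r\qquad\text{for all }i.
\]
Now fix $\rho$ and let $\rho'$ vary. The elements $H'$, and hence the elements $X'$, lie in at most $N!$ balls of radius $\ll r$. These balls meet $\ll r^d$ cosets of $L$, and the coset $X'+L$ determines $\rho'$.
\end{proof}

To pass from supercuspidal representations to arbitrary ones, we need to know how often a conjugate of $H\in\ft$ comes close to a parabolic subalgebra.

\begin{lemma}\label{lem:flag}
Fix a parabolic subalgebra $\fp\subseteq\g$. Let $H\in\ft$, $r\geq1$ and $t>0$. The set of those $k\in K$ for which there exists $X_1\in\fp$ with
\[
\norm{X_1-kH}\leq r\qquad\text{and}\qquad\Delta_{\g/\fp}(X_1)\geq t
\]
has measure $\ll r^d/t$.
\end{lemma}
\begin{proof}
Let $n=\dim\g/\fp$, so that $2n\leq d$. If $n=0$, the set is empty unless $t\leq1$, and there is nothing to prove. Otherwise, let $\mathcal F$ be the flag variety of conjugates of $\fp$. The map $k\mapsto k^{-1}\fp$ is a submersion from $K$ to $\mathcal F(\Q_p)$. The image of $\vol$ thus has locally bounded density in local coordinates.

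Let $E$ be a finite extension of $\Q_p$ that splits $T$, and extend the norm to $\g_E=\g\otimes E$. The torus $T$ has finitely many fixed points $\fp_w$ in $\mathcal F(E)$. Let $\fu_w$ be the sum of the root spaces not contained in $\fp_w$, and let $\Phi_w$ be the corresponding set of $n$ roots. The map $Y\mapsto e^Y\fp_w$ identifies $\fu_w$ with a Zariski open subset of $\mathcal F$ over $E$. By the Bruhat decomposition, these charts cover $\mathcal F$. Since $\mathcal F(E)$ is compact, each of its points is of the form $e^Y\fp_w$ with $Y\in\fu_w$ and $\norm{Y}\ll1$.

Let $k$ and $X_1$ be as in the statement, and write $k^{-1}\fp_E=e^Y\fp_w$ in this way. The element $X_2=e^{-Y}k^{-1}X_1$ lies in $\fp_w$ and satisfies $\norm{X_2-e^{-Y}H}\ll r$. We have $X_2-H\in\fp_w$ and $e^{-Y}H-H\in\fu_w$, and these subspaces are complementary. Hence
\[
\norm{X_2-H}\ll r\qquad\text{and}\qquad\norm{e^{-Y}H-H}\ll r.
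\]
Put $\Delta_w=\prod_{\alpha\in\Phi_w}\max(1,|\alpha(H)|)$. The first estimate and Lemma \ref{lem:eigen}, applied on $\g_E/\fp_w$, give
\[
t\leq\Delta_{\g/\fp}(X_1)=\Delta_{\g_E/\fp_w}(X_2)\ll r^n\Delta_w.
\]
Next, as in \eqref{eq:exp}, the vector $e^{-Y}H-H$ is the image of $[H,Y]$ under a unipotent operator. The inverse of this operator is a fixed polynomial in $\ad Y$, so it has norm $\ll 1$. The second estimate therefore gives $\norm{[H,Y]}\ll r$. Together with $\norm{Y}\ll1$, this shows that the coordinates of $Y$ in a basis of root vectors satisfy
\[
|Y_\alpha|\ll\frac r{\max(1,|\alpha(H)|)}\qquad(\alpha\in\Phi_w).
\]
By Lemma \ref{lem:box}, the points of $\mathcal F(\Q_p)$ in the bounded part of the chart which satisfy these inequalities form a set of measure $\ll r^n/\Delta_w\ll r^{2n}/t$. We conclude by summing over the indices $w$ that occur.
\end{proof}

\begin{proposition}\label{prop:mult}
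If $\pi$ is irreducible and $\rho\in\Irr(K)$ is $r$-close to $\ft$, then $m(\rho,\pi)\ll r^{2d}$.
\end{proposition}
\begin{proof}
We first reduce the problem to a supercuspidal representation of a Levi subgroup. We then bound the multiplicity by the measure of a subset of $K$, which we estimate with Lemma \ref{lem:flag}.

By Jacquet's theorem \cite{Ren10}, $\pi$ embeds in a representation induced from a standard parabolic subgroup, the inducing representation being an irreducible supercuspidal representation of its Levi factor. The group $K$ has finitely many orbits on each flag variety. By Mackey's decomposition and Frobenius reciprocity, $m(\rho,\pi)$ is therefore at most the sum of a bounded number of terms
\[
\dim\Hom_{K\cap P}(\rho,\sigma).
\]
Here the parabolic subgroup $P$ and its Levi factor $M$ are taken from a finite list that does not depend on $\pi$, and $\sigma$ is an irreducible supercuspidal representation of $M$, inflated to $P$. Twisting $\sigma$ by an unramified character does not affect its restriction to compact subgroups. We may thus assume that $\sigma$ is square-integrable.

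Write $\fp=\fm\oplus\fn$ for the Lie algebra of $P$. The form $\beta$ is non-degenerate on $\fm$, and $\fn$ is the orthogonal of $\fp$. Section \ref{sec:orbit} applies to $M$, with the group $K_M=K\cap M$ and the lattice $L_M\subseteq\fm$ dual to $\kk\cap\fm$. Put $\delta=\delta_{K_M}(\sigma)$, and let $\Omega(\sigma)\subseteq\fm$ be the union of the sets $\Omega_\tau$ for the $\tau\in\Irr(K_M)$ that occur in $\sigma$.

Fix $l\geq1$, depending only on $P$ and $M$, so large that the projection $\fp\to\fm$ sends $p^l\kk\cap\fp$ into $p\kk$ and commutes on it with the exponential. Let $Q=K_l\cap P=\exp(p^l\kk\cap\fp)$. The annihilator of $p^l\kk\cap\fp$ in $\g$ is $p^{-l}L+\fn$. Formula \eqref{eq:kirillov} applies on $Q$ both to $\rho$ and to any $\tau\in\Irr(K_M)$, and gives
\[
\dim\Hom_Q(\rho,\tau)=\frac{\#\{(X',X'')\in\Omega_\rho/L\times\Omega_\tau/L_M\mid X'-X''\in p^{-l}L+\fn\}}{\dim\rho\,\dim\tau}.
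\]
We multiply this by $m(\tau,\sigma)$ and sum over $\tau$. Corollary \ref{cor:degree}, applied to $M$, gives $m(\tau,\sigma)/\dim\tau\ll1/\delta$. The sets $\Omega_\tau$ are disjoint, and each $X'$ is paired with $\ll1$ classes $X''\in\fm/L_M$, because $\fm\cap(p^{-l}L+\fn)$ is bounded. Choose $X\in\Omega_\rho$ and $H\in\ft$ with $\norm{X-H}\leq r$, and let
\[
\mathcal K=\{k\in K\mid kX\in\Omega(\sigma)+p^{-l}L+\fn\}.
\]
Since $\Omega_\rho/L$ is a $K$-orbit with $(\dim\rho)^2$ elements, we obtain
\begin{equation}\label{eq:hom}
\dim\Hom_{K\cap P}(\rho,\sigma)\leq\dim\Hom_Q(\rho,\sigma)\ll\frac{\dim\rho}{\delta}\,\vol(\mathcal K).
\end{equation}

Let $\tau_0$ be a constituent of $\sigma|_{K_M}$ of dimension $\delta$. By Lemma \ref{lem:link}(2), every element of $\Omega(\sigma)$ is at distance $\ll1$ from an $M$-conjugate of an element of $\Omega_{\tau_0}^+$. By Lemma \ref{lem:size}, we have $\Delta_\fm\ll\delta^2$ on $\Omega_{\tau_0}^+$, and hence on its conjugates. For every $k\in\mathcal K$ we can therefore find $X_1\in\fp$ such that
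\[
\norm{X_1-kH}\ll r\qquad\text{and}\qquad\Delta_{\fp/\fn}(X_1)\ll\delta^2.
\]
As $\fn$ is dual to $\g/\fp$, we have $\Delta_\g(X_1)=\Delta_{\fp/\fn}(X_1)\,\Delta_{\g/\fp}(X_1)^2$. Lemmas \ref{lem:size} and \ref{lem:eigen} now give
\[
(\dim\rho)^2\ll r^dS(H)\ll r^d\Delta_\g(H)\ll r^{2d}\Delta_\g(k^{-1}X_1)\ll r^{2d}\,\delta^2\,\Delta_{\g/\fp}(X_1)^2.
\]
Thus $\Delta_{\g/\fp}(X_1)\gg r^{-d}\dim\rho/\delta$. By Lemma \ref{lem:flag}, we have $\vol(\mathcal K)\ll r^{2d}\delta/\dim\rho$, and \eqref{eq:hom} completes the proof.
\end{proof}

\section{Unitary characters are uniformly bounded}\label{sec:char}

We can now prove Theorem \ref{thmA}. In characteristic zero, $G$ has finitely many conjugacy classes of maximal tori. Since $\Theta_\pi$ and $\nu$ are class functions, it suffices to treat the regular elements $\gamma$ of the torus $T$ fixed in Section \ref{sec:adm}.

Let $\fq$ be the $T$-invariant complement of $\ft$ in $\g$, and write $X=X_\ft+X_\fq$ accordingly. Note that $[\g,\ft]\subseteq\fq$. The operators $\Ad(\gamma)$, $\gamma\in T$, are diagonal in a fixed basis over $\overline\Q_p$. Given $\gamma$, we can therefore choose a power $R\geq p$ of $p$, with $R\ll\nu(\gamma)$, which bounds the norms of:
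\begin{itemize}
\item the elements of $p^{-1}L$;
\item the projections onto $\ft$ and $\fq$;
\item the operator $\Ad(\gamma)$, and the inverse of $\Ad(\gamma)-1$ on $\fq$.
\end{itemize}
For $X\in\g$ we consider the compact set
\[
\mathcal E(X)=\left\{k\in K\ \middle|\ \begin{array}{l}\text{for every $j\geq0$ there exists $u\in K_j$}\\ \text{such that }\norm{u\gamma kX-kX}\leq R^3p^j\end{array}\right\}.
\]
The character will be controlled by the measure of these sets, and the following proposition is the main step.

\begin{proposition}\label{prop:volume}
Let $\rho\in\Irr(K)$ and $X\in\Omega_\rho$. If $\mathcal E(X)$ is not empty, then $\rho$ is $R^{13}$-close to $\ft$ and
\[
\vol(\mathcal E(X))\ll\frac{R^{17d}}{\dim\rho}.
\]
\end{proposition}

We need first a quantitative form of the fact that an element close to $\gamma$ can be conjugated into $T$.

\begin{lemma}\label{lem:conj}
Let $k\in\mathcal E(X)$ and let $j$ be such that $p^j\geq R^9$. There exists $w\in K$ with
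\[
\norm{\log w}\leq R^3p^{-j}\qquad\text{and}\qquad\norm{(wkX)_\fq}\leq R^4p^j.
\]
\end{lemma}
\begin{proof}
Let $u\in K_j$ be given by the definition of $\mathcal E(X)$, and put $\eta=R^2p^{-j}\leq R^{-7}$. For $\norm{Y}\leq\eta$, the three vectors $Y_\fq$, $Y_\ft$ and $\gamma Y_\fq$ have norm at most $R^2\eta$. We can thus write
\[
\log\big(e^{-Y_\fq}e^{Y_\ft}e^{\gamma Y_\fq}\big)=\Lambda(Y)+\Psi(Y),\qquad\text{with}\qquad\Lambda(Y)=Y_\ft+\gamma Y_\fq-Y_\fq.
\]
The linear map $\Lambda$ is invertible and $\norm{\Lambda^{-1}}\leq R^2$. The remainder $\Psi$ is a power series in the three vectors, with coefficients in $\Z_p$ and without terms of degree $0$ or $1$. It is therefore $R^4\eta$-Lipschitz in $Y$. As $R^6\eta<1$, the map $Y\mapsto\Lambda^{-1}(\log u-\Psi(Y))$ is a contraction of the ball of radius $\eta$. Let $Y$ be its fixed point, and put $w=e^{Y_\fq}$ and $t=e^{Y_\ft}$. Then
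\[
u\gamma=w^{-1}t\gamma w\qquad\text{and}\qquad\norm{\log w},\ \norm{\log t}\leq R^3p^{-j}\leq R^{-6}.
\]
The operator $\Ad(t\gamma)-1$ vanishes on $\ft$, and it differs from $\Ad(\gamma)-1$ by an operator of norm at most $R^{-5}$. It thus multiplies the norm of any vector of $\fq$ by at least $R^{-1}$. We conclude that
\[
R^{-1}\norm{(wkX)_\fq}\leq\norm{t\gamma wkX-wkX}=\norm{u\gamma kX-kX}\leq R^3p^j.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:volume}]
Lemma \ref{lem:conj} with $p^j=R^9$ shows that $\rho$ is $R^{13}$-close to $\ft$.

The exponential of the ball of radius $R^{-2}$ is a normal subgroup of index $R^{2d}$ in $K$. We bound the measure of the intersection of $\mathcal E(X)$ with one of its cosets. Fix $k\in\mathcal E(X)$, and let $k'=ke^Y$ be another element of $\mathcal E(X)$, with $\norm{Y}\leq R^{-2}$.

Let $j$ satisfy $p^j\geq R^9$, and let $w$ and $w'$ be given by Lemma \ref{lem:conj} for $k$ and $k'$. Put $B=wkX$ and $B'=w'k'X$. Then $B'=e^WB$, where $e^W=w'k'(wk)^{-1}$ and $\norm{W}\leq R^{-2}$. We estimate the $\fq$-component of $e^WB_\ft-B_\ft$ in two ways. Since $[W,B_\ft]\in\fq$, formula \eqref{eq:exp} shows that this component differs from $[W,B_\ft]$ by a vector of norm at most $R^{-1}\norm{[W,B_\ft]}$. Its norm is therefore $\norm{[W,B_\ft]}$. On the other hand, it equals $B'_\fq-(e^WB_\fq)_\fq$, which has norm at most $R^5p^j$. As $\norm{[W,B_\fq]}\leq R^4p^j$, we obtain
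\[
\norm{B'-B}=\norm{[W,B]}\leq R^5p^j.
\]
Define $Y_j\in\kk$ by $e^{Y_j}=(wk)^{-1}w'k'$. The elements $e^{Y_j}$ and $e^Y$ are congruent modulo the exponential of the ball of radius $R^3p^{-j}$, which is a normal subgroup containing $w$ and $w'$. Hence
\begin{equation}\label{eq:scales}
\norm{Y-Y_j}\leq R^3p^{-j}\qquad\text{and}\qquad\norm{[Y_j,X]}=\norm{B'-B}\leq R^5p^j.
\end{equation}

Let $b_i$ and $a_i$ be as in the definition of $S(X)$, and write $Y=\sum_iy_ib_i$. If $|a_i|\geq1$, then \eqref{eq:scales} gives
\[
|y_i|\leq\max\big(R^3p^{-j},\,R^5p^j|a_i|^{-1}\big).
\]
This holds for every $j$ with $p^j\geq R^9$, so we may choose $j$ in terms of $i$. Taking $R^9|a_i|^{1/2}\leq p^j\leq R^{10}|a_i|^{1/2}$, we find that $|y_i|\leq R^{15}|a_i|^{-1/2}$. The possible $Y$ thus form a set of measure at most $R^{15d}S(X)^{-1/2}$. We sum over the $R^{2d}$ cosets and apply Lemma \ref{lem:size}(1).
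\end{proof}

It remains to relate the sets $\mathcal E(X)$ to the character. To do so, we decompose the representation under all the groups $K_j$ at once, as in the construction of Gelfand--Tsetlin bases.

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\pi$ be an irreducible unitary representation. Choose $n$ so large that $\Theta_\pi$ is constant on $\gamma K_n$. If $e_n$ is the projection onto the $K_n$-invariant vectors, then $\Theta_\pi(\gamma)=\tr(e_n\pi(\gamma)e_n)$.

Consider the sequences $\underline\rho=(\rho_j)_{j\geq0}$ such that $\rho_j\in\Irr(K_j)$ for all $j$ and $\rho_j$ is trivial for $j\geq n$. The orthogonal projections $e_{\rho_j}$ commute, since $e_{\rho_i}$ commutes with $\pi(K_j)$ for $j\geq i$. The products
\[
\Pi_{\underline\rho}=e_{\rho_0}e_{\rho_1}\cdots e_{\rho_n}
\]
are therefore pairwise orthogonal projections with sum $e_n$. Only finitely many of them are non-zero, and $\Pi_{\underline\rho}\,e_{\rho_j}=\Pi_{\underline\rho}$ for all $j\geq0$. As $K$ normalizes $K_n$, we have
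\begin{equation}\label{eq:trace}
\Theta_\pi(\gamma)=\sum_{\underline\rho}\int_K\tr\big(\Pi_{\underline\rho}\,\pi(k^{-1}\gamma k)\,\Pi_{\underline\rho}\big)\,\mathrm dk.
\end{equation}

Fix $\underline\rho$ with $\Pi_{\underline\rho}\neq0$. We claim that there exists $X\in\Omega_{\rho_0}$ such that
\begin{equation}\label{eq:common}
\Omega^+_{\rho_j}=K_jX+p^{-j-1}L\qquad\text{for all }j\geq0.
\end{equation}
Indeed, Lemma \ref{lem:link}(1) with $g=1$ shows that $\Omega_{\rho_j}$ meets $\Omega_{\rho_{j+1}}+p^{-j-2}L$. Acting by $K_{j+1}$, we see that every $X_{j+1}\in\Omega_{\rho_{j+1}}$ is congruent modulo $p^{-j-2}L$ to some $X_j\in\Omega_{\rho_j}$. Start from any $X_n\in\Omega_{\rho_n}$, descend in this way and let $X=X_0$. Then $X-X_j\in p^{-j-1}L$, which gives \eqref{eq:common} for $j\leq n$. For $j\geq n$, Theorem \ref{thm:kirillov} gives $\Omega_{\rho_j}^+=p^{-j-1}L$. The case $j>n$ therefore follows from the case $j=n$.

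We show next that the integrand in \eqref{eq:trace} vanishes outside $\mathcal E(X)$. Let $g=k^{-1}\gamma k$ and suppose that $\Pi_{\underline\rho}\pi(g)\Pi_{\underline\rho}\neq0$. Given $j\geq0$, define $i$ by $p^i=Rp^j$. Then $e_{\rho_i}\pi(g)e_{\rho_i}\neq0$. By Lemma \ref{lem:link}(1) and \eqref{eq:common}, there are $u_1,u_2\in K_i$ and $B_1,B_2\in p^{-i-1}L$ such that
\[
g(u_1X+B_1)=u_2X+B_2.
\]
We have $\norm{B_1},\norm{B_2}\leq R^2p^j$ and $\norm{\Ad(g)}\leq R$. Hence $u'=u_2^{-1}gu_1g^{-1}$ belongs to $K_j$, and
\[
\norm{u'gX-X}=\norm{B_2-gB_1}\leq R^3p^j.
\]
The element $u=ku'k^{-1}\in K_j$ then satisfies $\norm{u\gamma kX-kX}\leq R^3p^j$. Thus $k\in\mathcal E(X)$.

Since $\pi$ is unitary, the integrand in \eqref{eq:trace} has absolute value at most $\rank\Pi_{\underline\rho}$. By Proposition \ref{prop:volume}, the term indexed by $\underline\rho$ vanishes unless $\rho_0$ is $R^{13}$-close to $\ft$, and its absolute value is $\ll R^{17d}\rank\Pi_{\underline\rho}/\dim\rho_0$. For a given $\rho\in\Irr(K)$, the ranks of the $\Pi_{\underline\rho}$ with $\rho_0=\rho$ add up to at most $m(\rho,\pi)\dim\rho$. Theorem \ref{thm:adm} finally gives
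\[
|\Theta_\pi(\gamma)|\ll R^{17d}\sum_{\rho\ R^{13}\text{-close to }\ft}m(\rho,\pi)\ll R^{17d}\,R^{39d}\ll\nu(\gamma)^{56d}.\qedhere
\]
\end{proof}

\appendix
\section{Two ultrametric estimates}\label{app}

This appendix contains the two lemmas used in Section \ref{sec:adm}. The first one is an ultrametric version of the theorems of Gershgorin and Bauer--Fike.

\begin{lemma}\label{lem:eigen}
Let $B$ be a diagonal matrix over $\overline\Q_p$ with entries $\lambda_1,\dots,\lambda_n$, and let $B'$ be a matrix whose entries have absolute value at most $r$, where $r\geq1$. The eigenvalues $\lambda_i'$ of $B+B'$ can be numbered so that $|\lambda_i-\lambda_i'|\leq r$ for all $i$. In particular, the ratio of $\prod_i\max(1,|\lambda_i|)$ to $\prod_i\max(1,|\lambda_i'|)$ lies between $r^{-n}$ and $r^n$.
\end{lemma}
\begin{proof}
Let $a\in\overline\Q_p$ and let $t\in p^\Q$ with $t>r$. Since the residue field is infinite, there is an $x$ with $|x-a|=t$ such that $|x-\lambda|=\max(t,|a-\lambda|)$ whenever $\lambda$ is one of the $\lambda_i$ or one of the $\lambda_i'$. The entries of $(x-B)^{-1}B'$ then have absolute value less than $1$, so that $|\det(x-B-B')|=|\det(x-B)|$. In other words,
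\[
\prod_i\max(t,|a-\lambda_i'|)=\prod_i\max(t,|a-\lambda_i|).
\]
For $t$ slightly larger than $r$, each side is a monomial in $t$, whose degree is the number of the corresponding eigenvalues in the closed ball of radius $r$ around $a$. Every such ball thus contains as many $\lambda_i$ as $\lambda_i'$. These balls partition $\overline\Q_p$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:box}
Let $\mathcal M$ be a $\Q_p$-analytic manifold of dimension $n$, with a measure that has locally bounded density in local coordinates. Let $E$ be a finite extension of $\Q_p$, and let $f_1,\dots,f_n:\mathcal M\to E$ be analytic functions whose Jacobian matrix is everywhere invertible over $E$. For every compact set $\mathcal C\subseteq\mathcal M$ there is a constant $C$ such that, for all $\epsilon_1,\dots,\epsilon_n>0$, the set
\[
\{x\in\mathcal C\mid |f_i(x)|\leq\epsilon_i\text{ for all }i\}
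\]
has measure at most $C\epsilon_1\cdots\epsilon_n$.
\end{lemma}
\begin{proof}
There are finitely many orderings of the $\epsilon_i$, so we may assume that $\epsilon_1\leq\dots\leq\epsilon_n$. By compactness, it is enough to work in a small ball around a given point, with coordinates $x_1,\dots,x_n$ and the Haar measure of $\Q_p^n$. After permuting the coordinates, all the leading principal minors of the Jacobian matrix at this point are non-zero. If the ball is small enough, there is then a constant $C'$ such that, for every $i$ and for any two points $x,x'$ of the ball whose coordinates of index larger than $i$ agree,
\[
\max_{l\leq i}|x_l-x_l'|\leq C'\max_{l\leq i}|f_l(x)-f_l(x')|.
\]
If $x$ and $x'$ belong to the set under consideration, the right hand side is at most $C'\epsilon_i$. Once $x_{i+1},\dots,x_n$ are fixed, the coordinate $x_i$ of a point of this set is thus confined to a ball of radius $C'\epsilon_i$. Integrating successively over $x_1,\dots,x_n$ gives the result.
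\end{proof}

\end{document}
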